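# Global regularity for planar compressible heat-conducting flows with constant conductivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the full compressible Navier–Stokes and magnetohydrodynamic equations on the two-dimensional torus, with constant shear viscosity, heat conductivity and resistivity. When the bulk viscosity is also constant, we prove that a smooth solution can break down only if its density becomes unbounded. No condition on the velocity, temperature or magnetic field is needed. When the bulk viscosity diverges at some maximal density, we prove that all smooth non-vacuum data, of any size, generate global smooth solutions. The problem is energy-critical, and the conserved energy gives no direct bound on the viscous dissipation. We obtain such a bound from a monotonicity formula for the temperature.

## 1. Introduction

Let $\rho,\theta>0$ and $u,B\in\mathbb R^3$ depend on $t$ and on $x\in\mathbb T^2=\mathbb R^2/\mathbb Z^2$. Write $\nabla=(\partial_1,\partial_2,0)$, $d=\operatorname{div}u$ and $\dot f=f_t+u\cdot\nabla f$. We consider

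$$
\begin{aligned}
\dot\rho+\rho d&=0,\\
\rho\dot u+\nabla P&=\mu\Delta u+\nabla\big((\mu+\lambda)d\big)+\operatorname{curl}B\times B,\\
\rho\dot\theta+Pd&=\kappa\Delta\theta+Q,\\
\dot B+dB-B\cdot\nabla u&=\eta\Delta B,\qquad \operatorname{div}B=0,
\end{aligned}\tag{1.1}
$$

where $Du$ is the symmetric gradient and

$$P=p(\rho)\theta,\qquad Q=2\mu|Du|^2+\lambda d^2+\eta|\operatorname{curl}B|^2 .$$

The coefficients $\mu,\kappa,\eta$ are positive constants, $\lambda=\lambda(\rho)$, and the specific heat is normalized to 1. For $p=R\rho$ and constant $\lambda$, this is the system of Huang and Li [1] for flows independent of $x_3$. For $B=0$ it is the Navier–Stokes–Fourier system.

### Previous results

*Blow-up criteria.* In three dimensions, Huang and Li [1] proved that a solution persists as long as $\rho$ is bounded and $u$ satisfies Serrin's condition. For $B=0$, Feireisl, Wen and Zhu [2] replaced the velocity condition by one on the temperature, confirming a conjecture of Nash [3]. Weak-type versions are in [4]. Three-dimensional implosions were constructed in [5] for barotropic flows, and recently by Gu and Huang [6] with heat conduction.

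In two dimensions the density alone controls barotropic flows [7, 8]. With heat conduction, the known criteria require more:

- $\nabla u\in L^1_tL^\infty_x$ (Jiang and Ou [9]);
- upper bounds on both $\rho$ and $\theta$ (Fang, Zi and Zhang [10]);
- $\operatorname{div}u\in L^1_tL^\infty_x$ (Wang [11]).

Each of these conditions implies that the density is bounded.

*Global large solutions.* Vaigant and Kazhikhov [12] proved global regularity for planar barotropic flows with $\lambda=\rho^\beta$ and $\beta>3$. Huang and Li [13] reached $\beta>4/3$. Fan, Jiang, Li and Lü [14] treat a class of laws that includes $\beta>1$. Lei and Song [15] recently extended this theory to heat-conducting gases with a degenerate conductivity $\kappa_0\theta^\alpha$.

A conductivity that grows with temperature dominates at small scales. Constant conductivity is the critical case: the scaling

$$(\rho,u,\theta,B)\mapsto(\rho,Lu,L^2\theta,LB)(Lx,L^2t)$$

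preserves both (1.1) and the total energy in the plane. To my knowledge, no global regularity theorem for arbitrary large planar data was known in this case.

### Results

Put $\zeta=\mu+\lambda$ and $\nu=2\mu+\lambda$. Our structural hypothesis is the following.

**(H)** For some $\rho_*<\infty$ we have $\lambda,p\in C^\infty([0,\rho_*))$, $\inf\zeta>0$, $p'>0$, and

$$p^2\le C\rho\nu,\qquad p'\le C\nu,\qquad (1+p)|\nu'|\le C\nu^2 .$$

For the ideal gas $p=R\rho$, the three inequalities say only that $1/\nu$ is Lipschitz. Initial data are always smooth, with $\rho_0>0$, $\theta_0>0$ and $\operatorname{div}B_0=0$.

**Theorem 1 (global regularity).** *Assume (H) and $\lambda(\rho)\to\infty$ as $\rho\to\rho_*$. For all initial data with $\rho_0<\rho_*$, system (1.1) has a unique smooth solution on $\mathbb T^2\times[0,\infty)$, with $0<\rho<\rho_*$ and $\theta>0$.*

Examples are given by $\lambda=(\rho_*-\rho)^{-s}$, with $s\ge1$ for the ideal gas and $s\ge2$ for the covolume gas $p=R\rho/(1-\rho/\rho_*)$. Singular bulk viscosities of this kind model close packing; see [16]. For the ideal gas, $\lambda$ may be constant up to an arbitrarily large density.

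**Theorem 2 (only the density can blow up first).** *Let $p=R\rho$. Let $\lambda$ be a constant, or any smooth function on $[0,\infty)$, with $\mu+\lambda>0$. If a smooth solution of (1.1) has maximal existence time $T^*<\infty$, then*

$$\limsup_{t\to T^*}\|\rho(t)\|_\infty=\infty .$$

So for planar periodic flows, the Serrin condition of [1] and the temperature condition of Nash can both be deleted. Both theorems rest on the following estimate.

**Theorem 3 (the energy controls subcritical norms).** *Assume (H) and let $T_0>0$. There are $C$ and $\tau_0>0$, depending only on $T_0$, the coefficients, the mass and the total energy, such that every smooth solution on $[0,T]$ with $T\ge T_0$, $0<\rho<\rho_*$ and $\theta>0$ satisfies*

$$\int\rho\theta^2(T)\,\mathrm dx+\int_{T-\tau_0}^T\Big(\int Q\,\mathrm dx\Big)^4\mathrm dt\le C .$$

We do not treat boundaries or initial vacuum. We also do not decide whether the density can actually blow up when $\lambda$ is constant or a power of $\rho$.

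### Idea of the proof

Viscosity turns kinetic energy into heat, and pressure turns heat back into kinetic energy. Energy conservation does not limit the number of such cycles.

We show that $\int\rho\theta/(1+A(T-t)\theta)$ is nondecreasing for a suitable constant $A$. This bounds the dissipation in the region where $\theta\lesssim(T-t)^{-1}$. Since $1/(\tau|\log\tau|)$ is not integrable at $\tau=0$, there is a time $T-\tau$ at which this part of the dissipation rate is much smaller than $1/(\tau|\log\tau|)$. An entropy estimate shows that the hotter region is negligible at that time. The logarithmic gain pays exactly for the logarithms lost near vacuum and near close packing, so the smallness propagates up to time $T$.

## 2. Preliminaries

In Sections 2–4 we work with a solution as in Theorem 3. Constants depend only on the coefficients, the mass $\bar\rho=\int\rho$, and the energy

$$\int\Big(\tfrac12\rho|u|^2+\rho\theta+\tfrac12|B|^2\Big).$$

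Both quantities are conserved. Put $U=(u,B)$ and $\mathcal M=B\otimes B-\frac12|B|^2I$, so that $\operatorname{curl}B\times B=\operatorname{div}\mathcal M$.

Since $|Du|^2\ge d^2/2$ and $\zeta$ is comparable to $\nu$,

$$Q\ge\zeta d^2,\qquad Q\ge c\big(|Du|^2+\nu d^2+|\operatorname{curl}B|^2\big).\tag{2.1}$$

By (H), there is $A\ge1$ such that

$$P^2/\nu\le C\rho\theta^2,\qquad |Pd|\le\tfrac12Q+(A-1)\rho\theta^2 .\tag{2.2}$$

For a pair of vector fields $V=(v,\tilde B)$, define the time-dependent quadratic form

$$\mathfrak a[V]=\int\mu|\nabla v|^2+\zeta(\operatorname{div}v)^2+\eta|\nabla\tilde B|^2=\int\mu|\operatorname{curl}v|^2+\nu(\operatorname{div}v)^2+\eta|\nabla\tilde B|^2 .$$

The two quantities to be estimated are

$$a(t)=\int Q=\mathfrak a[U],\qquad \Theta(t)=\int\rho\theta^2 .$$

By conservation of mass, the sets $\{\rho\ge\bar\rho/2\}$ and $\Omega=\{\rho\le(\bar\rho+\rho_*)/2\}$ have measure at least $c$. Also $\nu\le C$ on $\Omega$. Poincaré's inequality therefore gives

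$$\|f\|_{H^1}\le C\|\nabla f\|_2+C\min\Big\{\int\rho|f|,\ \|f/\sqrt\nu\|_2\Big\}.\tag{2.3}$$

We also use the standard planar inequalities

$$\|f\|_r\le C\sqrt r\,\|f\|_{H^1}\quad(2\le r<\infty),\qquad \|f\|_4^2\le C\|f\|_2\|f\|_{H^1}.\tag{2.4}$$

Finally, test the induction equation with $|B|^{r-2}B$, where $r=4$ or $8$. The stretching and transport terms are at most $C\sqrt a\,\||B|^{r/2}\|_4^2$. By (2.4) and absorption into the diffusion term,

$$\frac{\mathrm d}{\mathrm dt}\|B\|_r^r\le C(1+a)\|B\|_r^r\qquad(r=4,8).\tag{2.5}$$

## 3. The monotonicity formula and a good time

**Lemma 4.** *With $\tau=T-t$,*

$$\frac{\mathrm d}{\mathrm dt}\int\frac{\rho\theta}{1+A\tau\theta}\ \ge\ \int\frac{\frac12Q+\rho\theta^2}{(1+A\tau\theta)^2}+\int\frac{2A\kappa\tau|\nabla\theta|^2}{(1+A\tau\theta)^3}.$$

*Proof.* Let $\phi(t,\theta)=\theta/(1+A\tau\theta)$. Then

$$\phi_\theta=(1+A\tau\theta)^{-2},\qquad \phi_{\theta\theta}=-2A\tau(1+A\tau\theta)^{-3},\qquad \phi_t=A\theta^2\phi_\theta .$$

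Hence

$$\frac{\mathrm d}{\mathrm dt}\int\rho\phi=\int\phi_\theta\,(Q-Pd+A\rho\theta^2)-\kappa\int\phi_{\theta\theta}|\nabla\theta|^2 .$$

Now use (2.2). ∎

This is a time-dependent renormalization of the temperature equation. It is an integral counterpart of the classical maximum principle for $1/\theta$.

**Proposition 5.** *Given $\varepsilon\in(0,1)$ and $k_0\ge3$, there is $k_1$ with the following property. If $T\ge2/k_0$, there are $k\in[k_0,k_1]$ and $t_0\in[T-2/k,\,T-1/k]$ such that, with*

$$m=\varepsilon k/\log k,$$

*the following hold at time $t_0$:*

1. $\Theta+\|B\|_4^4\le m$.
2. *For every $\ell\ge m$ there is a smooth $V_\ell$ with $\mathfrak a[V_\ell]\le\ell$ and $\|U-V_\ell\|_2^2\le\ell^{-4}$.*

*Proof.* We take $\delta>0$ sufficiently small compared with $\varepsilon$, and then enlarge $k_0$ as needed.

*Step 1: choice of the time.* For dyadic $k\ge k_0$ let $J_k=[T-2/k,T-1/k]$ and

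$$I_k=\int_{\{\theta\le k\}}\Big(Q+\rho\theta^2+\frac{|\nabla\theta|^2}{k}\Big),\qquad S_k=\int\Big(\frac{Q}{k+\theta}+|\nabla\log(k+\theta)|^2\Big).$$

The monotone quantity in Lemma 4 lies between $0$ and the energy. Therefore

$$\sum_k\int_{J_k}I_k\,\mathrm dt\le C.$$

Dividing the temperature equation by $k+\theta$ and using (2.2) gives

$$\frac{\mathrm d}{\mathrm dt}\int\rho\log(1+\theta/k)\ge cS_k-A\int\rho\theta .$$

Since $0\le\int\rho\log(1+\theta/k)\le C/k$, it follows that $\int_{J_k}S_k\,\mathrm dt\le C/k$.

The sum of $1/\log k$ over dyadic $k$ diverges. So there is $k_1$, independent of $T$, such that some $k\in[k_0,k_1]$ has $\int_{J_k}I_k\,\mathrm dt\le\delta/(3\log k)$. By Chebyshev's inequality there is $t_0\in J_k$ at which

$$I_k\le\delta k/\log k,\qquad S_k\le C.\tag{3.1}$$

The rest of the proof takes place at this time.

*Step 2: the hot set is tiny.* Let $f=\min(\theta/k,1)$. Then $\|\nabla f\|_2^2\le\delta/\log k$ and $\int\rho f\le C/k$. By (2.3) and (2.4),

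$$\|f\|_{\log k}\le C\sqrt\delta\le e^{-100}.$$

Hence $|\{\theta>k\}|\le k^{-100}$.

By (3.1) and (2.3), $\log(1+\theta/k)$ is bounded in $H^1$. Expanding the exponential and using (2.4) gives $\|k+\theta\|_{100}\le Ck$.

Let $E=\{\theta>h\}$ with $h\ge k$. Using the first bound when $h\le k^2$ and the second when $h\ge k^2$, we get $|E|\le Ch^{-50}$. Hölder's inequality then gives

$$\|1_EQ^{1/2}\|_{3/2}\le S_k^{1/2}\|k+\theta\|_6^{1/2}|E|^{1/12}\le Ch^{-3}.\tag{3.2}$$

It also gives $\Theta\le I_k+C\|\theta\|_4^2\,k^{-50}\le m/2$.

*Step 3: decomposition of $U$.* Let $\mathbb P$ be the Leray projector and $c_E=|\Omega|^{-1}\int_Ed$. Define $W=(w,b)$ by

$$w=2\,\mathbb P\Delta^{-1}\operatorname{div}(1_EDu)+\nabla\Delta^{-1}(1_Ed-c_E1_\Omega),\qquad b=-\Delta^{-1}\operatorname{curl}(1_E\operatorname{curl}B).$$

By (2.1), (3.2), the Calderón–Zygmund inequality and the embedding $W^{1,3/2}\subset L^4$,

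$$|c_E|+\|W\|_4\le Ch^{-3}.$$

Let $V=U-W=(v,\tilde B)$. Since $\Delta u=2\operatorname{div}Du-\nabla d$ and $\Delta B=-\operatorname{curl}\operatorname{curl}B$,

$$\begin{aligned}
\operatorname{div}v&=1_{E^c}d+c_E1_\Omega,\\
\operatorname{curl}v&=2\operatorname{curl}\Delta^{-1}\operatorname{div}(1_{E^c}Du),\\
\nabla\tilde B&=-\nabla\Delta^{-1}\operatorname{curl}(1_{E^c}\operatorname{curl}B).
\end{aligned}$$

As $\nu\le C$ on $\Omega$, it follows that

$$\mathfrak a[V]\le C+C\int_{\{\theta\le h\}}Q .$$

For $h=k$, (3.1) gives $\mathfrak a[V]\le C\delta k/\log k\le m/2$. By (2.4) we also get $\|B\|_4^4\le C(1+\mathfrak a[V])\le m/2$. This proves (1).

For any $h\ge k$, the bound on $S_k$ gives $\mathfrak a[V]\le C_1h$. Given $\ell\ge m$, take $h=\max\{k,\ell/(2C_1)\}$. Then $\mathfrak a[V]\le\ell/2$ and $\|W\|_2^2\le C\ell^{-6}\le\ell^{-4}/2$. Approximating $V$ in $H^1$ by a smooth field proves (2). ∎

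## 4. Propagation from the good time

We need two linear estimates along the given flow. The linear equations below are uniformly parabolic with smooth coefficients on $[0,T]$, so they have smooth solutions. The estimates depend on neither $\inf\rho$ nor $\sup\nu$.

**Lemma 6.** *If $V=(v,\tilde B)$ solves*

$$\rho\dot v=\mu\Delta v+\nabla(\zeta\operatorname{div}v),\qquad \dot{\tilde B}=\eta\Delta\tilde B,\tag{4.1}$$

*then*

$$\frac{\mathrm d}{\mathrm dt}\mathfrak a[V]\le C_2\big(1+a\log(e+a)\big)\,\mathfrak a[V].$$

*Proof.* For the magnetic part, (2.4) gives

$$\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|\nabla\tilde B\|_2^2+\eta\|\Delta\tilde B\|_2^2\le C\int|\nabla u||\nabla\tilde B|^2\le C\sqrt a\,\|\nabla\tilde B\|_2\|\Delta\tilde B\|_2 ,$$

and Young's inequality concludes.

For the velocity part, put $g=\nu\operatorname{div}v$, $\varpi=\operatorname{curl}v$, and

$$y=\int g^2/\nu+\mu|\varpi|^2,\qquad y_1=\int\rho|\dot v|^2,\qquad n=|\nabla v|^2+g^2/\nu .$$

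The equation reads $\rho\dot v=\nabla g-\mu\operatorname{curl}\varpi$, and the two terms on the right are orthogonal in $L^2$. With (2.3) and the div–curl estimate in $L^4$, this yields

$$\|g\|_{H^1}^2+\|\varpi\|_{H^1}^2+\|n\|_2\le C(y+y_1),\qquad \|n\|_1\le Cy .$$

Test the equation with $\dot v$. Commuting $\nabla$ with the material derivative produces errors $O(|\nabla u||\nabla v|)$. Also $|\dot\nu|=\rho|\nu'd|\le C\nu^2|d|$. Hence

$$y'+2y_1\le C\int(|g|+|\varpi|)|\nabla u||\nabla v|+C\int|d|g^2\le C\sqrt a\,\Big(\int(g^2+|\varpi|^2)\,n\Big)^{1/2}.$$

If $y=0$ the right side vanishes. Otherwise put $z=1+y_1/y$ and $r=2+\log z$. As in Desjardins [7],

$$\int(g^2+|\varpi|^2)\,n\le\|(g,\varpi)\|_{2r}^2\,\|n\|_1^{1-2/r}\|n\|_2^{2/r}\le Cr\,y^2z^{1+2/r}\le Cy^2z\log(ez).$$

Thus

$$y'/y\le2+C\sqrt{az\log(ez)}-2z.$$

If the last two terms have a positive sum, then $z/\log(ez)\le Ca$, so $\log(ez)\le C\log(e+a)$. In that case Young's inequality bounds their sum by $Ca\log(e+a)$. ∎

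**Lemma 7.** *Let $K(\tau)=\big(\tau^{-1}\log(e/\tau)\big)^{1/2}$. For $0<t-t_0\le1$,*

$$\Theta(t)^{1/2}\le\Theta(t_0)^{1/2}+C\int_{t_0}^tK(t-s)\,(a+\Theta)(s)\,\mathrm ds .$$

*Proof.* We use Nash's argument [3]. Solutions of $\rho\dot\varphi=\kappa\Delta\varphi$ have nonincreasing $\int\rho|\varphi|$ and $\int\rho\varphi^2$. Suppose $\int\rho|\varphi|\le1$ at time $s$, and let $y=\int\rho\varphi^2$. By Hölder's inequality, (2.3) and (2.4),

$$y^{1-1/r}\le\Big(\int\rho|\varphi|^r\Big)^{1/r}\le C\sqrt r\,(1+\|\nabla\varphi\|_2).$$

Choosing $r=2\log(e+y)$ gives

$$y'=-2\kappa\|\nabla\varphi\|_2^2\le C-\frac{cy^2}{\log(e+y)}.$$

A large multiple of $K(t-s)^2$ is a supersolution of this inequality for $0<t-s\le1$. Hence $y(t)\le CK(t-s)^2$.

Now apply Duhamel's formula to the temperature equation. The source $(Q-Pd)/\rho$ has $L^1(\rho\,\mathrm dx)$ norm at most $C(a+\Theta)$, by (2.2). ∎

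### Proof of Theorem 3

Fix $c_0\in(0,1)$ with $e^{2C_2c_0}\le2$. Let $\varepsilon$ be small, to be fixed at the end. Apply Proposition 5 with $k_0$ so large that $2/k_0\le\min(c_0,T_0)$ and $m^5\ge k$. The constants below do not depend on $\varepsilon$ or $k$.

Suppose that $t_1\in(t_0,T]$ satisfies

$$\sup_{[t_0,t_1]}\Theta\le4m,\qquad \int_{t_0}^{t_1}a\log(e+a)\,\mathrm dt\le c_0 .\tag{4.2}$$

This holds for $t_1$ near $t_0$. We will improve both bounds. By (2.5), $\|B\|_4^4\le Cm$ on $[t_0,t_1]$.

*Step 1: a level-set inequality.* We compare $U$ with solutions of (4.1), in the spirit of Caffarelli and Peral [17]. For $\ell\ge m$, the set $\{t\in(t_0,t_1):a(t)>\ell\}$ is a disjoint union of open intervals $(s,s')$. On each of them solve (4.1) with the following data:

- if $s>t_0$, then $a(s)=\ell$, and we take $V(s)=U(s)$;
- if $s=t_0$, we take $V(s)=V_\ell$.

In both cases Lemma 6 and (4.2) give $\mathfrak a[V]\le2\ell$ on $(s,s')$.

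The difference $W=U-V=(w,b)$ solves

$$\rho\dot w-\mu\Delta w-\nabla(\zeta\operatorname{div}w)=\operatorname{div}\mathcal M-\nabla P,\qquad \dot b-\eta\Delta b=B\cdot\nabla u-dB .$$

Test these equations with $w$ and $b$. In the first, Young's inequality leaves the error $C\int(|B|^4+P^2/\nu)\le Cm$. In the second, the source and transport terms are at most $C\sqrt a\,(\|b\|_4^2+\|B\|_4^2)$. Using (2.4), and $m\le a$ on $(s,s')$, we find

$$\frac{\mathrm d}{\mathrm dt}\int(\rho|w|^2+|b|^2)+\mathfrak a[W]\le C(1+a)\|b\|_2^2+C\sqrt{ma}.$$

By Gronwall's inequality and (4.2),

$$\int_s^{s'}\mathfrak a[W]\,\mathrm dt\le C\|W(s)\|_2^2+C\int_s^{s'}\sqrt{ma}\,\mathrm dt .$$

Now $a\le2\mathfrak a[V]+2\mathfrak a[W]\le4\ell+2\mathfrak a[W]$, and $W(s)=0$ unless $s=t_0$. Summing over the intervals gives

$$\int(a-4\ell)_+\,\mathrm dt\le C\sqrt m\int_{\{a>\ell\}}\sqrt a\,\mathrm dt+C\ell^{-4}\qquad(\ell\ge m).\tag{4.3}$$

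Here and in Step 2, time integrals are over $(t_0,t_1)$.

*Step 2: closing the bootstrap.* Multiply (4.3) by $\ell^2$ and integrate over $\ell\in[m,\infty)$. This gives

$$c\int_{\{a\ge8m\}}a^4\,\mathrm dt\le C\sqrt m\int a^{7/2}\,\mathrm dt+\frac Cm .$$

Since $t_1-t_0\le2/k$ and $m^5\ge k$, Young's inequality yields

$$\int a^4\,\mathrm dt\le Cm^4/k .\tag{4.4}$$

We have $\log(e+a)\le\log k+\log(e+a/m)$. So (4.4) and Hölder's inequality imply

$$\int a\log(e+a)\,\mathrm dt\le C\,\frac{m\log k}{k}=C\varepsilon .$$

Also $\|K\|_{L^{4/3}(0,2/k)}\le Ck^{-1/4}\sqrt{\log k}$. Lemma 7, (4.2) and (4.4) then give

$$\Theta^{1/2}\le\sqrt m+Cm\sqrt{\frac{\log k}{k}}=\sqrt m\,(1+C\sqrt\varepsilon)\qquad\text{on }[t_0,t_1].$$

For small $\varepsilon$ both bounds in (4.2) are strictly improved. By continuity, (4.2) and (4.4) hold with $t_1=T$. Since $m\le k\le k_1$, the theorem follows with $\tau_0=1/k_1$. ∎

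## 5. Estimates on the acceleration

Assume (H), and consider a smooth solution on $[0,T^*)$ with $T^*<\infty$, $0<\rho<\rho_*$ and $\theta>0$. From now on constants may depend on this solution, but not on $t$. By Theorem 3 and (2.5),

$$\sup_{t<T^*}\big(\Theta+\|B\|_8\big)+\int_0^{T^*}a^4\,\mathrm dt\le C .\tag{5.1}$$

We follow Hoff's method of material derivatives [18], taking care never to use an upper bound on $\nu$. Let $G=\nu d-P$ be the effective viscous flux and $\omega=\operatorname{curl}u$. Define

$$X=1+a,\qquad Y=1+\int\rho|\dot u|^2+|\dot B|^2+|\nabla\theta|^2,\qquad \mathcal D=\int|\nabla\dot U|^2+\nu\dot d^{\,2}+\rho\dot\theta^2 ,$$

where $\dot d$ is the material derivative of $\operatorname{div}u$.

**Proposition 8.** $\ \sup_{t<T^*}Y+\int_0^{T^*}\mathcal D\,\mathrm dt<\infty$.

*Proof.* Put

$$q=|\nabla U|^2+\nu d^2,\qquad \Phi=1+\theta+|G|+|B|^2,\qquad \Gamma=X^{2/3}Y^{4/3}.$$

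Then $Q\le Cq$ and $\int q\le CX$. Since $\nu|d|\le(1+p)\Phi$, hypothesis (H) gives

$$\nu d^2\le C\Phi^2,\qquad |\dot\nu|\le C\nu\Phi,\qquad (Pd)^2\le C\rho\Phi^2q,\qquad \dot P^2/\nu\le C\rho\dot\theta^2+C\Phi^2q .\tag{5.2}$$

*Step 1: elliptic estimates.* The balance of mechanical energy reads

$$a=\int Pd-\rho u\cdot\dot u-B\cdot\dot B-\tfrac12|B|^2d .$$

By (5.1) the right side is at most $C\sqrt a+CY^{1/2}$. Hence $X\le CY^{1/2}$.

The induction equation gives $\|B\|_{H^2}\le C(Y^{1/2}+\|B\|_\infty X^{1/2})$. Combined with $\|B\|_\infty\le C\|B\|_8^{4/5}\|B\|_{H^2}^{1/5}$, this yields

$$\|B\|_{H^2}\le CY^{1/2},\qquad \|B\|_\infty^2\le CY^{1/5}.$$

The momentum equation can be written as

$$\nabla G-\mu\operatorname{curl}\omega=\rho\dot u-\operatorname{div}\mathcal M.\tag{5.3}$$

Since $\|G/\sqrt\nu\|_2^2\le CX$, (2.3) gives $\|(G,\omega,\theta)\|_{H^1}+\|\Phi\|_8\le CY^{1/2}$.

Let $\mathcal R=\int q^2+\Phi^2q$. By the div–curl estimate, (2.4) and (5.2),

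$$\mathcal R\le C\int|\omega|^4+|\nabla B|^4+\Phi^2q\le CXY+C\|\Phi\|_8^2\|q\|_1^{1/2}\|q\|_2^{1/2}\le CXY+CYX^{1/2}\mathcal R^{1/4}.$$

Therefore

$$\mathcal R+XY+\|B\|_\infty^2Y\le C\Gamma .\tag{5.4}$$

*Step 2: evolution inequalities.* Write $\mathrm{Err}=\Gamma+\sqrt{\Gamma\mathcal D}$. We use the identity

$$\partial_t\partial_jf+\operatorname{div}(u\,\partial_jf)=\partial_j(\dot f+fd)-\partial_i(f\,\partial_ju_i).\tag{5.5}$$

*Velocity.* We have $\rho\dot u=\operatorname{div}\mathbb S$, where

$$\mathbb S=\mu\nabla u+FI+\mathcal M,\qquad F=\zeta d-P=G-\mu d .$$

Note that $|\mathbb S|+|F|\le C(\Phi+\sqrt q)$. Apply $\partial_t+\operatorname{div}(u\,\cdot)$, use (5.5), and test with $\dot u$. By (5.4),

$$\frac12\frac{\mathrm d}{\mathrm dt}\int\rho|\dot u|^2+\mu\|\nabla\dot u\|_2^2+\int\dot F\operatorname{div}\dot u\le C\,\mathrm{Err}.$$

Now $\operatorname{div}\dot u=\dot d+\sigma$, where $\sigma=\partial_iu_j\,\partial_ju_i$. By (5.2),

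$$\dot F\dot d=\zeta\dot d^{\,2}+(\dot\nu d-\dot P)\dot d\ge\tfrac12\zeta\dot d^{\,2}-C\rho\dot\theta^2-C\Phi^2q .$$

The remaining term is treated like the pressure in incompressible flow (compare [19]):

$$\int\dot F\sigma=\frac{\mathrm d}{\mathrm dt}\int F\sigma-\int F(\dot\sigma+\sigma d),\qquad |\dot\sigma+\sigma d|\le C\sqrt q\,(|\nabla\dot u|+q).$$

Altogether,

$$\frac{\mathrm d}{\mathrm dt}\int\Big(\frac12\rho|\dot u|^2+F\sigma\Big)+\int\mu|\nabla\dot u|^2+\frac12\zeta\dot d^{\,2}\le C\int\rho\dot\theta^2+C\,\mathrm{Err}.\tag{5.6}$$

*Magnetic field.* Write $\dot B=\eta\Delta B+N$ with $N=B\cdot\nabla u-dB$. By (5.5),

$$\ddot B+d\dot B=\eta\operatorname{div}\big(\nabla\dot B+O(q)\big)+\dot N+Nd,$$

and $|\dot N+Nd|\le C\big(|\nabla u||\dot B|+|B||\nabla\dot u|+|B|q\big)$. By (2.4),

$$\int|\nabla u||\dot B|^2\le C(XY)^{1/2}(Y+\mathcal D)^{1/2}.$$

Testing with $\dot B$ and using (5.4) therefore gives

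$$\frac12\frac{\mathrm d}{\mathrm dt}\|\dot B\|_2^2+\eta\|\nabla\dot B\|_2^2\le C\,\mathrm{Err}.\tag{5.7}$$

*Temperature.* The equation gives $\|\Delta\theta\|_2^2\le C(\mathcal D+\Gamma)$, so $\int|\nabla u||\nabla\theta|^2\le C\,\mathrm{Err}$. By (5.2),

$$|\dot Q+Qd|\le C\sqrt q\,\big(|\nabla\dot U|+\sqrt\nu\,|\dot d|+q+\Phi\sqrt q\big).\tag{5.8}$$

Test the temperature equation with $\dot\theta$, and use

$$\int Q\dot\theta=\frac{\mathrm d}{\mathrm dt}\int\theta Q-\int\theta(\dot Q+Qd).$$

Estimating $\int Pd\,\dot\theta$ by (5.2), we obtain

$$\frac{\mathrm d}{\mathrm dt}\int\Big(\frac\kappa2|\nabla\theta|^2-\theta Q\Big)+\frac12\int\rho\dot\theta^2\le C\,\mathrm{Err}.\tag{5.9}$$

Inequality (5.8) also gives $|X'|\le CX^{1/2}(\mathcal D+\Gamma)^{1/2}$.

*Step 3: the combined functional.* Define

$$Z=\int\Big(\frac12\rho|\dot u|^2+F\sigma+\frac12|\dot B|^2\Big)+A_1\int\Big(\frac\kappa2|\nabla\theta|^2-\theta Q\Big)+A_2X^{5/2}.$$

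Choose $A_1$ so large that (5.9) absorbs the term $C\int\rho\dot\theta^2$ in (5.6). By (5.4),

$$\int|F\sigma|+\theta Q\le C(X\Gamma)^{1/2}=CX^{5/6}Y^{2/3}.$$

So $Z\ge cY$ once $A_2$ is large. From Step 2 and Young's inequality,

$$Z'+c\mathcal D\le C\Gamma+CX^4 .\tag{5.10}$$

*Step 4: absorbing $\Gamma$.* The equations give

$$\begin{aligned}
\int\rho|\dot u|^2&=-\int(\mu\nabla u+\mathcal M):\nabla\dot u-\int F\dot d-\int F\sigma,\\
\int|\dot B|^2&=-\eta\int\nabla B:\nabla\dot B+\int N\cdot\dot B,\\
\kappa\int|\nabla\theta|^2&=\int\theta\,(Q-Pd-\rho\dot\theta).
\end{aligned}$$

We have $\|F/\sqrt\nu\|_2^2+\|P/\sqrt\nu\|_2^2\le CX$. With (5.1) and (5.4), these identities imply $Y\le CX^{1/2}(\mathcal D+\Gamma)^{1/2}$. Hence, for every $\delta>0$,

$$\Gamma\le CX^{4/3}(\mathcal D+\Gamma)^{2/3}\le\delta(\mathcal D+\Gamma)+C_\delta X^4 .$$

So (5.10) improves to $Z'+c\mathcal D\le CX^4$. The right side is integrable by (5.1). ∎

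## 6. Proofs of Theorems 1 and 2

By the local theory of hyperbolic–parabolic systems [20], smooth admissible data generate a unique smooth solution on a maximal interval $[0,T^*)$. Suppose $T^*<\infty$. For Theorem 2, suppose also that $\rho$ is bounded, and set $\rho_*=2\sup\rho$. Then (H) holds in both cases, and Proposition 8 applies. We show that the solution extends past $T^*$.

*Step 1: bounds on the density.* By (2.3), $\dot U\in L^2_tH^1$. By Step 1 of Proposition 8, $B\in L^\infty_tH^2$. Elliptic estimates for (5.3) and for the temperature equation then give

$$n(t):=1+\|(G,\omega,\theta)\|_{W^{1,4}}\in L^2(0,T^*).$$

Let $\Lambda(\rho)=\int_{\bar\rho}^\rho\nu(r)\,r^{-1}\,\mathrm dr$. Along particle paths,

$$\dot\Lambda=-\nu d=-G-P\le\|G\|_\infty\le Cn .$$

So $\Lambda(\rho)$ is bounded above.

In Theorem 1, $1/\nu$ is Lipschitz and tends to $0$ at $\rho_*$. Thus $\nu\ge c/(\rho_*-\rho)$, and $\Lambda\to\infty$ at $\rho_*$. It follows that $\sup\rho<\rho_*$. In Theorem 2 this holds by the choice of $\rho_*$.

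Now $P\le C\theta\le Cn$, so $\Lambda(\rho)$ is also bounded below. Since $\Lambda(0+)=-\infty$, we get $\inf\rho>0$. Moreover, (2.2) and the maximum principle give $\theta\ge(1/\min\theta_0+At)^{-1}$.

*Step 2: the density gradient.* We argue as in [1, 13]. From $d=(G+P)/\nu$ and the div–curl estimate,

$$\|\nabla^2u\|_4\le Cn\,y,\qquad y:=e+\|\nabla\rho\|_4 .$$

The Beale–Kato–Majda type inequality (see [13]) states that

$$\|\nabla u\|_\infty\le C(1+\|d\|_\infty+\|\omega\|_\infty)\log(e+\|\nabla^2u\|_4).$$

Differentiating the continuity equation therefore gives

$$y'\le C\|\nabla u\|_\infty\,y+C\|\nabla^2u\|_4\le Cn\log(e+n)\,y\log y .$$

So $y$ is bounded, and $u\in L^2_tW^{2,4}$.

*Step 3: temperature and magnetic field.* Since $G,\omega,\theta,\nabla B\in L^\infty_tH^1$, we have $U\in L^\infty_tW^{1,r}$ for all $r<\infty$. The induction equation then gives $B\in L^2_tW^{2,4}$.

Both $\rho_t$ and $\nabla\rho$ lie in $L^\infty_tL^4$, so $\rho$ is uniformly Hölder continuous in $(x,t)$. Also $\nabla\theta\in L^\infty_tL^2\cap L^2_tH^1\subset L^4_{t,x}$. Hence

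$$\theta_t-\frac\kappa\rho\Delta\theta=\frac{Q-Pd}{\rho}-u\cdot\nabla\theta\in L^4_{t,x}.$$

The parabolic $L^4$ estimate for continuous coefficients [21] gives $\theta_t,\nabla^2\theta\in L^4_{t,x}$. In particular, $\theta$ is bounded.

*Step 4: higher derivatives.* Let $v=(u,\theta,B)$ and $\Psi=(\rho,v)$. We have shown that $\Psi$ stays in a compact set of admissible states, that $\nabla v\in L^2_tL^\infty$, and that $\nabla\Psi\in L^4_{t,x}$.

The equations for $v$ have the form $v_t=\operatorname{div}(\mathbb A(\rho)\nabla v)+f$. Here $\mathbb A$ is positive definite, and $f$ is a sum of terms $c(\Psi)\partial\Psi$ and $c(\Psi)\,\partial\Psi\,\partial v$. For each integer $s\ge3$, the standard product and commutator estimates give

$$\frac{\mathrm d}{\mathrm dt}\|\Psi\|_{H^s}^2+c\|\nabla v\|_{H^s}^2\le C(1+\|\nabla v\|_\infty^2)\|\Psi\|_{H^s}^2+C\|\nabla\Psi\|_4^2\|v\|_{W^{s,4}}^2 .$$

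By (2.4), the last term is at most

$$\tfrac c2\|\nabla v\|_{H^s}^2+C(1+\|\nabla\Psi\|_4^4)\|\Psi\|_{H^s}^2.$$

Gronwall's inequality now bounds every $H^s$ norm on $[0,T^*)$.

The solution therefore converges to smooth admissible data as $t\to T^*$, and the local theory continues it beyond $T^*$. This contradicts maximality and proves Theorems 1 and 2. ∎
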